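\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\STame}{STame}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ax}{\langle f\rangle}

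\title[Normal subgroups of polynomial automorphism groups]{Degrees of compositions of birational maps and normal subgroups of polynomial automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the group of polynomial automorphisms of Jacobian one of the affine $n$-space is not simple, for every $n\geq 3$ and over every field. More precisely, this group, its tame subgroup and the Cremona group of rank $n$ are acylindrically hyperbolic.

Our proof needs neither generators for these groups nor the Sarkisov program. It combines the reverse Khovanskii--Teissier inequality with an estimate on Jacobians, and shows that degrees multiply, up to a constant, in every reduced product through a large power of one explicit automorphism.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a field, and let $\Cr_n(k)$ be the Cremona group of rank $n$, that is, the group of birational self-maps of $\PP^n_k$. An element $g\in\Cr_n(k)$ is given by $n+1$ coprime forms of a common degree, denoted by $\deg g$. The Cremona group contains the group $\Aut(\Af^n_k)$ of polynomial automorphisms, which in turn contains the tame group $\Tame_n(k)$ generated by the affine and the triangular automorphisms. The Jacobian determinant is a homomorphism from $\Aut(\Af^n_k)$ to $k^*$. We write $\SAut(\Af^n_k)$ for its kernel and $\STame_n(k)$ for the group of tame elements of this kernel, so that
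\begin{equation*}
\STame_n(k)\subset\SAut(\Af^n_k)\subset\Aut(\Af^n_k)\subset\Cr_n(k).
\end{equation*}

A classical problem of affine algebraic geometry asks whether $\SAut(\Af^n_{\mathbb{C}})$ is simple as an abstract group. Danilov \cite{Dan} gave a negative answer for $n=2$ in 1974, by applying small cancellation theory to the amalgamated product structure of $\Aut(\Af^2_k)$ (see also \cite{FL,MO}). In dimension three and characteristic zero, Lamy and Przytycki \cite{LP} proved that $\STame_3(k)$ is acylindrically hyperbolic, hence not simple. Their argument relies on the reduction theory of Shestakov--Umirbaev \cite{SU}, which is specific to tame automorphisms in three variables. In the opposite direction, Lewis \cite{Lew} showed in characteristic zero that every non-trivial automorphism of Jacobian one which is a product of affine maps and at most four triangular maps has a large normal closure. To our knowledge, the problem has remained open for $\SAut(\Af^n_{\mathbb{C}})$ when $n\geq3$, and for $\STame_n(\mathbb{C})$ when $n\geq4$.

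More is known about Cremona groups. Cantat--Lamy \cite{CL} for algebraically closed fields, and Lonjou \cite{Lo} in general, proved that $\Cr_2(k)$ is not simple, using its action on an infinite dimensional hyperbolic space. For $n\geq 3$ and $k\subset\mathbb{C}$, Blanc--Lamy--Zimmermann \cite{BLZ} constructed quotients of $\Cr_n(k)$ from the Sarkisov program (see also \cite{BSY}), and Zikas \cite{Zi} split $\Cr_3(\mathbb{C})$ as a free product. Lin--Shinder \cite{LS} found further quotients by motivic methods, in particular for all infinite fields when $n\geq5$. The non-simplicity of $\Cr_n(k)$ does not, however, pass to its subgroups.

Our aim is to treat all these groups together, in every dimension and characteristic. We do so through the following notion of Bestvina--Fujiwara \cite{BF}, which does pass to subgroups.

\begin{defn}
Let a group $\Gamma$ act by isometries on a Gromov hyperbolic geodesic space $(\mathcal{X},d_{\mathcal{X}})$, and let $o\in\mathcal{X}$. An element $f\in\Gamma$ is \emph{loxodromic} if $t\mapsto f^to$ is a quasi-isometric embedding of $\ZZ$. It is moreover \emph{WPD} if for every $r>0$ there is $t\geq1$ such that only finitely many $g\in\Gamma$ satisfy
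\begin{equation*}
d_{\mathcal{X}}(o,go)\leq r\quad\text{and}\quad d_{\mathcal{X}}(f^to,gf^to)\leq r .
\end{equation*}
\end{defn}

For each $n\geq3$, we write down in Section \ref{sec auto} an element $f\in\STame_n(k)$ defined over the prime field. Our first theorem settles the problem (see Section \ref{sec end}).

\begin{thrmx}\label{thrmx simple}
Let $k$ be any field and let $n\geq3$. There is an integer $N\geq1$ such that the normal closure of $f^N$ in $\Cr_n(k)$ is a non-trivial free group. Consequently, no group $\Gamma$ with
\begin{equation*}
\STame_n(k)\subset\Gamma\subset\Cr_n(k)
\end{equation*}
is simple. In particular, $\SAut(\Af^n_k)$ is not simple.
\end{thrmx}

The theorem also shows that $\Cr_n(k)$ is not simple over any field, finite fields included. We deduce it from the following statement (see Theorem \ref{thrm wpd}).

\begin{thrmx}\label{thrmx wpd}
Let $k$ be any field and let $n\geq3$. Then the following properties hold.
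\begin{enumerate}
\item The group $\Cr_n(k)$ acts by isometries on a Gromov hyperbolic geodesic space, and $f$ is a loxodromic WPD element for this action.
\item Every group $\Gamma$ with $\STame_n(k)\subset\Gamma\subset\Cr_n(k)$ is acylindrically hyperbolic. In particular, every countable group embeds in a quotient of $\Gamma$.
\end{enumerate}
\end{thrmx}

Our starting point is the way in which Dang and Xiao \cite{DX} use the reverse Khovanskii--Teissier inequality of \cite{LX}, following \cite{Dang}. This inequality dominates a positive class by a multiple of a reference class, and the multiple is a single intersection number. In the proof of \cite[Theorem D]{DX} the reference class is moved by the dynamics, and a gap in the dynamical degrees then forces certain products to vanish. We move the hyperplane class both forwards and backwards by $f$, and use the same mechanism to prove that
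\begin{equation}\label{eq intro}
\deg h\leq 2^{n-1}\left(\frac{\deg(h f^t)}{\deg f^t}+\frac{\deg(h f^{-t})}{\deg f^{-t}}\right)
\end{equation}
for all $h\in\Cr_n(k)$ and $t\geq1$ (see Theorem \ref{thrm valley}). Thus the sequence $\deg(hf^t)$ grows at the maximal rate on each side of its minimum. This suggests a definition.

\begin{defn}
A map $g\in\Cr_n(k)$ is \emph{left reduced} if $\deg g\leq\deg(f^tg)$ for all $t\in\ZZ$. It is \emph{right reduced} if $\deg g\leq\deg(gf^t)$ for all $t\in\ZZ$.
\end{defn}

The main estimate of the paper reverses the submultiplicativity of degrees for reduced maps (see Theorem \ref{thrm cancel} and Corollary \ref{cor cancel}).

\begin{thrmx}\label{thrmx cancel}
There are constants $c>0$ and $T\geq1$ such that
\begin{equation*}
\deg(hf^tg)\geq c\,\deg(h)\deg(f^t)\deg(g)
\end{equation*}
whenever $h\in\Cr_n(k)$ is right reduced, $g\in\Cr_n(k)$ is left reduced, and $|t|\geq T$.
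\end{thrmx}

The constants do not depend on $g$ and $h$, and this uniformity is the content of the theorem. For a single map, fine estimates on the degrees of the iterates have been obtained from related positivity arguments by Xie \cite{Xie} and Hu \cite{Hu}.

Let us describe the proof and the origin of its other ingredients. The map $f$ is a regular automorphism in the sense of Sibony \cite{Si}. The counterpart of \eqref{eq intro} for composition on the left is the function field version of the height inequality of Kawaguchi \cite{Ka} and Lee \cite{Lee}. Now split $hf^tg$ as $h'g'$, with many factors $f$ on each side. The loss of degree in this product is bounded by the Jacobian divisor of $g'$, weighted by the multiplicities of $h'$. This is a localized form of the Noether--Fano inequality, which we obtain from a lemma of Tougeron \cite{To}. Almost all of the Jacobian divisor of $g'$ is sent to a part of the hyperplane at infinity where the multiplicities of $h'$ are small. They are small because $f$ is only mildly ramified at infinity, a phenomenon familiar from the equidistribution of preimages of hypersurfaces (see \cite{FJ}).

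Theorem \ref{thrmx cancel} says that $\ax$ is contracting for the distance defined by the logarithm of the degree. It is an analog of Algom-Kfir's theorem \cite{AK} on axes in Outer space. We pass from it to Theorems \ref{thrmx wpd} and \ref{thrmx simple} with the general tools of Bestvina--Bromberg--Fujiwara \cite{BBF} and Dahmani--Guirardel--Osin \cite{DGO}.

\subsection*{Organization}
Section \ref{sec prelim} contains the two inequalities on degrees that we need, and the results quoted from geometric group theory. The automorphism $f$ is constructed in Section \ref{sec auto}. Theorem \ref{thrmx cancel} is proved in Section \ref{sec degrees}. In Section \ref{sec axis}, we study the projection onto $\ax$ and deduce Theorems \ref{thrmx simple} and \ref{thrmx wpd}.

\section{Preliminaries}\label{sec prelim}

We fix $n\geq3$ and set $m=n-1$. Degrees are unchanged by field extensions, and we assume that $k$ is algebraically closed until Section \ref{sec end}. We write $G=\Cr_n(k)$ and $hg=h\circ g$. The coordinates on $\Af^n$ are $x_0,\dots,x_m$, and $H=\{z=0\}\subset\PP^n$ is the hyperplane at infinity.

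\subsection{The reverse Khovanskii--Teissier inequality}
Given finitely many elements of $G$, choose a normal projective variety $W$ with a birational morphism to $\PP^n$, on which they all become morphisms. For instance, one can normalize their joint graph. Let $L_g$ be the pull-back of the hyperplane class by $g:W\to\PP^n$, and let $L=L_{\mathrm{id}}$. These classes are nef, and $L_g^n=1$.

For $\mathbb{Q}$-Cartier classes on $W$, we write $A\preceq B$ if $B-A$ is the class of an effective divisor. In this case $A\cdot\Theta\leq B\cdot\Theta$ for every product $\Theta$ of $n-1$ nef classes.

In codimension one, the reverse Khovanskii--Teissier inequality is Siu's inequality, which dominates a nef class $A$ by $n\frac{A\cdot B^{n-1}}{B^n}B$ for $B$ nef and big. Our reference classes come from projective spaces. For these, the factor $n$ can be dropped and the proof is elementary.

\begin{lem}\label{lem rKT}
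For $g,h\in G$, we have $L_h\cdot L_g^{n-1}=\deg(hg^{-1})$ and
\begin{equation*}
L_h\preceq (L_h\cdot L_g^{n-1})\,L_g .
\end{equation*}
\end{lem}

\begin{proof}
Let $P_0,\dots,P_n$ be coprime forms of degree $b$ defining $hg^{-1}$. Their pull-backs by $g$ are sections of $bL_g$ which define the morphism $h:W\to\PP^n$. Hence $bL_g-L_h$ is the class of an effective Cartier divisor, supported on their common zeros. The image of this divisor by $g$ has codimension at least two, so its intersection with $L_g^{n-1}$ is zero.
\end{proof}

In particular, we recover the classical bounds
\begin{equation}\label{eq submult}
\deg(hg)\leq\deg(h)\deg(g),\qquad \deg(g^{-1})=L\cdot L_g^{n-1}\leq(\deg g)^{n-1}.
\end{equation}

\subsection{Jacobian estimates}
For a polynomial $P$ in $r$ variables, we define the Hasse derivatives by $P(y+a)=\sum_\nu \partial^\nu P(y)\,a^\nu$, where $\nu\in\mathbb{N}^r$. Thus $\mult_yP$ is the least $|\nu|$ with $\partial^\nu P(y)\neq0$. The next lemma comes from Tougeron's implicit function theorem \cite{To}. We include the proof, since we use it in every characteristic.

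\begin{lem}\label{lem tougeron}
Let $F:\Af^r\dashrightarrow\Af^r$ be a rational map which is regular at $x$. Assume that its Jacobian determinant has finite multiplicity $j$ at $x$. Then for every polynomial $P$ and every $\nu$,
\begin{equation}\label{eq toug1}
\mult_x(P\circ F)\leq\mult_x\big((\partial^\nu P)\circ F\big)+(2j+1)|\nu| .
\end{equation}
In particular,
\begin{equation}\label{eq toug2}
\mult_x(P\circ F)\leq(2j+1)\mult_{F(x)}P .
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma(s)=x+s\xi$ be a general line through $x$. Then $\Delta=\det DF(\gamma)\in k[[s]]$ has order $j$, and $(\partial^\nu P)(F(\gamma))$ has order $\mult_x((\partial^\nu P)\circ F)$. Let $U$ be the adjugate matrix of $DF(\gamma)$. For $v\in(sk[[s]])^r$, Taylor's formula gives
\begin{equation*}
F(\gamma+\Delta Uv)=F(\gamma)+\Delta^2\big(v+S(v)\big),
\end{equation*}
where $S$ is a vector of power series over $k[[s]]$ whose terms have degree at least two in $v$. By successive approximation, $v\mapsto v+S(v)$ is a bijection of $(sk[[s]])^r$. So for every $a\in k^r$, the arc $F(\gamma)+s^{2j+1}a$ is the image under $F$ of an arc through $x$. Therefore the series
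\begin{equation*}
P\big(F(\gamma)+s^{2j+1}a\big)=\sum_\nu s^{(2j+1)|\nu|}(\partial^\nu P)(F(\gamma))\,a^\nu
\end{equation*}
has order at least $\mult_x(P\circ F)$ for all $a$. As $k$ is infinite, the same holds for the coefficient of each $a^\nu$, which is \eqref{eq toug1}. To get \eqref{eq toug2}, choose $\nu$ with $|\nu|=\mult_{F(x)}P$ and $\partial^\nu P(F(x))\neq0$.
\end{proof}

Let $g\in G$ and let $E\subset\PP^n$ be a prime divisor. The map $g$ is regular at the generic point of $E$, and we denote the image of this point by $c_E(g)$. Let $e_E(g)\geq0$ be the coefficient of $E$ in $g^*H$. Let $j_E(g)\geq 0$ be the order along $E$ of the Jacobian determinant of $g$ in local charts; it is finite since $g$ is birational. The form $\omega=dx_0\wedge\dots\wedge dx_m$ has divisor $-(n+1)H$, so
\begin{equation}\label{eq jE}
j_E(g)=\ord_E(g^*\omega)+(n+1)e_E(g).
\end{equation}
Taking degrees, we get
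\begin{equation}\label{eq sums}
\sum_Ee_E(g)\deg E=\deg g,\qquad\sum_Ej_E(g)\deg E=(n+1)(\deg g-1).
\end{equation}

For $h\in G$ and $y\in\PP^n$, let $\mult_y(h)$ be the least multiplicity at $y$ of the $n+1$ coprime forms defining $h$. It is at most $\deg h$.

\begin{cor}\label{cor drop}
Let $g,h\in G$. For each prime divisor $E$, let $\mu_E=\mult_{g(x)}(h)$, where $x$ is a general point of $E$. Then
\begin{equation*}
\deg(h)\deg(g)-\deg(hg)\leq3\sum_E\mu_E\,j_E(g)\deg E .
\end{equation*}
\end{cor}

\begin{proof}
Substitute the forms defining $g$ in those defining $h$. The left hand side is the degree $\sum_E \lambda_E\deg E$ of the greatest common divisor of the resulting forms, where $\lambda_E$ is its order along $E$. By \eqref{eq toug2} at a general point of $E$, we have $\lambda_E\leq(2j_E(g)+1)\mu_E$. If $\lambda_E>0$, then $g$ maps $E$ into the base locus of $h$, which has codimension at least two. In that case $j_E(g)\geq1$, so $2j_E(g)+1\leq3j_E(g)$.
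\end{proof}

\subsection{Projection axioms and WPD elements}
We quote two results from geometric group theory. The first is contained in \cite[Theorems A and B]{BBF}.

\begin{thrm}[Bestvina--Bromberg--Fujiwara]\label{thrm BBF}
Let $\mathbf{Y}$ be a collection of geodesic spaces which are hyperbolic with a common constant. For distinct $X,Y\in\mathbf{Y}$, let $\pi_Y(X)$ be a non-empty subset of $Y$, and set $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$. Assume that for some $\theta$:
\begin{enumerate}
\item[(P0)] $\diam\pi_Y(X)\leq\theta$ for all $X\neq Y$;
\item[(P1)] if $X,Y,Z$ are distinct and $d_Y(X,Z)>\theta$, then $d_Z(X,Y)\leq\theta$;
\item[(P2)] for all $X,Z$, only finitely many $Y\neq X,Z$ satisfy $d_Y(X,Z)>\theta$.
\end{enumerate}
Then there is a hyperbolic geodesic space $\mathcal{C}(\mathbf{Y})$ containing disjoint isometric copies of the spaces $Y\in\mathbf{Y}$, in which the nearest point projection of $X$ to $Y$ has uniformly bounded diameter for $X\neq Y$. Any group action on the disjoint union of the spaces $Y$ which preserves the metrics and the projections extends to an isometric action on $\mathcal{C}(\mathbf{Y})$.
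\end{thrm}

For the second, see \cite[Chapters 5, 6 and 8]{DGO} and \cite[Theorem 1.2]{Os}. Its first part is the criterion used in \cite{Lo} for the plane.

\begin{thrm}[Dahmani--Guirardel--Osin, Osin]\label{thrm DGO}
Let $\Gamma$ act by isometries on a hyperbolic geodesic space, with a loxodromic WPD element $f$.
\begin{enumerate}
\item For some $N\geq1$, the normal closure of $f^N$ in $\Gamma$ is a free group.
\item If $\Gamma$ is not virtually cyclic, then $\Gamma$ is acylindrically hyperbolic, and every countable group embeds in a quotient of $\Gamma$.
\end{enumerate}
\end{thrm}

\section{A regular automorphism with small ramification at infinity}\label{sec auto}

\subsection{The construction}
Fix an integer $D\geq4(2m)^m$. If $k$ has characteristic $p>0$, we also require that $D\equiv-1\pmod{p^2}$. Then $D\neq0$ in $k$. Moreover, the roots of $Ds^{D-1}+1$ are simple, except in characteristic two, where they are double.

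For $1\leq j\leq m$, define a homogeneous map $\phi_j=(\phi_{j,1},\dots,\phi_{j,m})$ in the variables $x'=(x_1,\dots,x_m)$ by
\begin{equation*}
\phi_{j,j}=x_j^D,\qquad\phi_{j,i}=x_i^D+x_ix_j^{D-1}\quad(i\neq j).
\end{equation*}
It vanishes only at the origin, and its Jacobian determinant is not identically zero. Set
\begin{equation*}
\tau_m(x_0,\dots,x_m)=\big((-1)^mx_m,\ x_0+\phi_{m,1},\ x_1+\phi_{m,2},\ \dots,\ x_{m-1}+\phi_{m,m}\big).
\end{equation*}
As $\phi_{m,i}$ involves only $x_i$ and $x_m$, this is a triangular automorphism followed by a signed cyclic permutation, both of Jacobian one. Let $\tau_j$ be the conjugate of $\tau_m$ by the map exchanging $x_j$ and $x_m$.

\begin{defn}
We set
\begin{equation*}
f=\tau_m\circ\dots\circ\tau_1\in\STame_n(k),\qquad\Phi=\phi_m\circ\dots\circ\phi_1,\qquad d_+=D^m,\qquad d_-=d_+^m .
\end{equation*}
We denote by $I^+$ the point $\{z=x_1=\dots=x_m=0\}$ of $H$, and by $I^-$ the linear subspace $\{z=x_0=0\}$ of $H$.
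\end{defn}

Note that $I^+\cap I^-=\emptyset$, and that $d_+\neq d_-$ because $n\geq3$. By the leading part of a polynomial map we mean its homogeneous part of top degree.

\begin{lem}\label{lem regular}
Let $t\geq1$. Then $\deg f^{\pm t}=d_\pm^t$. The leading part of $f^t$ is $(0,\Phi^t(x'))$, and that of $f^{-t}$ is $(x_0^{d_-^t},0,\dots,0)$ up to sign. Consequently, $f^{\pm t}$ is a morphism on $\PP^n\setminus I^\pm$, it pulls $H$ back to $d_\pm^tH$ on this open set, and it maps $H\setminus I^\pm$ into $I^\mp$.
\end{lem}

\begin{proof}
The leading part of $\tau_j$ is $(0,\phi_j(x'))$. If $y=\tau_m(x)$, then
\begin{equation*}
x_m=(-1)^my_0,\qquad x_{m-1}=y_m-x_m^D,\qquad x_{i-1}=y_i-x_i^D-x_ix_m^{D-1}\quad(1\leq i<m).
\end{equation*}
By descending induction, the leading part of $x_i$ as a polynomial in $y$ is $y_0^{D^{m-i}}$ up to sign. So every $\tau_j^{-1}$ has leading part $(x_0^{D^m},0,\dots,0)$ up to sign. In each of the two families, compositions of leading parts are non-zero, so they are the leading parts of the compositions. The last assertions follow by homogenizing.
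\end{proof}

Hence, for every $g\in G$, every prime divisor $E$ and every $t\geq0$,
\begin{equation}\label{eq poles}
c_E(g)\notin I^\pm\quad\Longrightarrow\quad e_E(f^{\pm t}g)=d_\pm^t\,e_E(g).
\end{equation}
For given $g$ and $E$, the hypothesis holds for at least one sign.

\subsection{Ramification estimates}
The next proposition is the reason for composing $m$ different conjugates of $\tau_m$.

\begin{prop}\label{prop ram}
Let $t\geq1$, let $x\in H\setminus I^\pm$, and let $Q$ be a form on $\PP^n$ which does not vanish identically on $I^\mp$. Then
\begin{equation*}
\mult_x(Q\circ f^{\pm t})\leq2^{-t}d_\pm^t\deg Q .
\end{equation*}
\end{prop}

\begin{proof}
For the lower sign, $f^{-t}(x)$ is the point $I^+$, so the multiplicity is zero.

For the upper sign, view the maps $\phi_j$ as separable endomorphisms of $\PP^{m-1}$. The ramification divisor of $\phi_j$ has degree $m(D-1)$. By \eqref{eq toug2}, for every non-zero form $P$ and every $y\in\PP^{m-1}$,
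\begin{equation*}
\mult_y(P\circ\phi_j)\leq2mD\,\mult_{\phi_j(y)}P .
\end{equation*}
In the chart $x_j=1$, the Jacobian determinant of $\phi_j$ is $\prod_{i\neq j}(Dx_i^{D-1}+1)$, whose multiplicities are at most $2(m-1)$. So if $y_j\neq0$, the factor $2mD$ can be replaced by $4m$.

Given $y\in\PP^{m-1}$, let $j$ be the first index with $y_j\neq0$. On the hyperplane $x_i=0$, the map $\phi_i$ raises each coordinate to the power $D$. Thus $\phi_{j-1}\circ\dots\circ\phi_1(y)$ has the same vanishing coordinates as $y$, and the better factor applies to $\phi_j$. We obtain
\begin{equation}\label{eq half}
\mult_y(P\circ\Phi)\leq4m(2mD)^{m-1}\mult_{\Phi(y)}P\leq\tfrac12d_+\mult_{\Phi(y)}P .
\end{equation}

Now let $P=Q|_{I^-}$, a non-zero form in $x'$. The restriction of $Q\circ f^t$ to $H$ is $P(\Phi^t(x'))$. Restriction does not decrease multiplicities, and the projection $H\setminus I^+\to\PP^{m-1}$ is smooth. So $\mult_x(Q\circ f^t)$ is at most the multiplicity of $P\circ\Phi^t$ at the image of $x$. We conclude by iterating \eqref{eq half}, since the multiplicities of $P$ are at most $\deg Q$.
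\end{proof}

\begin{rmk}
Some condition of this kind is needed. The product of two H\'enon maps of equal degree is a regular automorphism of $\Af^4$, but its centralizer contains $\ZZ^2$, so it is never a loxodromic WPD element. Its map at infinity has totally ramified fixed points.
\end{rmk}

\section{Degrees of compositions}\label{sec degrees}

In this section, we first compare the degree of a map with four asymptotic degrees. We then control multiplicities at infinity and prove Theorem \ref{thrmx cancel}.

\subsection{The asymptotic degrees}

\begin{defn}
For $g\in G$, we set
\begin{equation*}
\alpha^\pm(g)=\lim_{t\to+\infty}\frac{\deg(f^{\pm t}g)}{d_\pm^t},\qquad
\beta^\pm(g)=\lim_{t\to+\infty}\frac{\deg(gf^{\pm t})}{d_\pm^t}.
\end{equation*}
\end{defn}

By \eqref{eq submult}, the four sequences are non-increasing, and
\begin{equation}\label{eq range}
(\deg g)^{1-n}\leq\frac{1}{\deg(g^{-1})}\leq\alpha^\pm(g),\ \beta^\pm(g)\leq\deg g .
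\end{equation}
For all $t\in\ZZ$, we also have
\begin{equation}\label{eq scale}
\alpha^\pm(f^tg)=d_\pm^{\pm t}\alpha^\pm(g),\qquad\beta^\pm(gf^t)=d_\pm^{\pm t}\beta^\pm(g).
\end{equation}

\begin{thrm}\label{thrm valley}
For every $g\in G$, the following properties hold.
\begin{enumerate}
\item $\deg g\leq\alpha^+(g)+\alpha^-(g)$. If $g\in\Aut(\Af^n)$, then $\deg g=\max(\alpha^+(g),\alpha^-(g))$.
\item $\deg g\leq2^{m}\big(\beta^+(g)+\beta^-(g)\big)$.
\end{enumerate}
\end{thrm}

\begin{proof}
By \eqref{eq poles}, every prime divisor $E$ satisfies
\begin{equation*}
e_E(g)\leq d_+^{-t}e_E(f^tg)+d_-^{-t}e_E(f^{-t}g).
\end{equation*}
Summing with \eqref{eq sums} and letting $t\to+\infty$ gives the inequality in (1). If $g\in\Aut(\Af^n)$, only $E=H$ contributes, and \eqref{eq poles} gives $\alpha^\pm(g)=\deg g$ for one sign.

We turn to (2). Fix $t\geq1$, and work on a variety $W$ on which $g$, $f^t$ and $f^{-t}$ are morphisms. Put $e=d_+^t$, so that $d_-^t=e^{n-1}$, and set
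\begin{equation*}
A=\frac{L_{f^t}}{e},\qquad B=\frac{L_{f^{-t}}}{e^{n-1}},\qquad b_+=\frac{\deg(gf^t)}{e},\qquad b_-=\frac{\deg(gf^{-t})}{e^{n-1}} .
\end{equation*}
Represent $L$, $A$ and $B$ by the effective divisors obtained by pulling back $H$. By Lemma \ref{lem regular}, $A$ coincides with $L$ over $\PP^n\setminus I^+$, and $B$ coincides with $L$ over $\PP^n\setminus I^-$. These two open sets cover $\PP^n$, hence
\begin{equation}\label{eq LAB}
L\preceq A+B .
\end{equation}

We now apply Lemma \ref{lem rKT} with the reference classes $L_{f^t}$ and $L_{f^{-t}}$. It gives $L_g\preceq\deg(gf^{-t})L_{f^t}$ and $L_g\preceq\deg(gf^t)L_{f^{-t}}$, that is,
\begin{equation}\label{eq dom}
L_g\preceq b_-e^nA,\qquad L_g\preceq b_+e^nB .
\end{equation}
It also gives $L_{f^t}\preceq e^2L_{f^{-t}}$, so that $A^i\cdot B^{n-i}\leq e^{i-(n-1)(n-i)}=e^{n(i-m)}$. Thus all the products of $A$ and $B$ except $A^m\cdot B$ are small:
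\begin{equation}\label{eq small}
A^n=e^{-n},\qquad A^i\cdot B^{n-i}\leq e^{-n}\quad(0\leq i<m).
\end{equation}
From \eqref{eq dom} and \eqref{eq small} we get $L_g\cdot A^m\leq b_-$, and $L_g\cdot A^i\cdot B^{m-i}\leq b_+$ for $i<m$. By \eqref{eq LAB},
\begin{equation*}
\deg g=L_g\cdot L^m\leq L_g\cdot(A+B)^m\leq2^m(b_++b_-).
\end{equation*}
This is \eqref{eq intro}, and (2) follows by letting $t\to+\infty$.
\end{proof}

\begin{cor}\label{cor reduced}
Let $\delta_0=1/(2^nd_-)$. If $g$ is left reduced, then $\alpha^\pm(g)\geq\delta_0\deg g$ for both signs. If $h$ is right reduced, then $\beta^\pm(h)\geq\delta_0\deg h$ for both signs.
\end{cor}

\begin{proof}
We have $d_-\geq d_+\geq2^n$. By Theorem \ref{thrm valley}, \eqref{eq scale} and \eqref{eq range},
\begin{equation*}
\deg h\leq\deg(hf^{\pm1})\leq2^m\big(d_\pm\beta^\pm(h)+d_\mp^{-1}\beta^\mp(h)\big)\leq2^md_-\beta^\pm(h)+\tfrac12\deg h .
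\end{equation*}
The same computation applies to $g$ and $\alpha^\pm$.
\end{proof}

\subsection{Multiplicities at infinity}

\begin{prop}\label{prop mult}
Let $\delta,\varepsilon\in(0,1)$. There is an integer $r_0$ with the following property. If $h\in G$ satisfies $\beta^\pm(h)\geq\delta\deg h$ for a given sign, then there is an integer $r\in[0,r_0]$ such that
\begin{equation*}
\mult_x(hf^{\pm r})\leq\varepsilon\deg(hf^{\pm r})\qquad\text{for all }x\in H\setminus I^\pm .
\end{equation*}
\end{prop}

\begin{proof}
Let $\eta=\varepsilon/(4n+6)$, and fix $t$ with $2^{-t}\leq\eta$. Put $F=f^{\pm t}$ and $d=\deg F$.

\medskip
\textbf{Step 1}: We find a time at which almost no degree is lost.

We have $\deg(hF^i)\geq\delta d^i\deg h$ for all $i\geq0$. Fix $i_0$ with $(1-\eta/d)^{i_0}<\delta$. Then there is $i<i_0$ such that the map $h_1=hF^i$, whose degree we call $b$, satisfies
\begin{equation*}
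\deg(h_1F)\geq(d-\eta)b .
\end{equation*}
Let $P_0,\dots,P_n$ be the coprime forms defining $h_1$. The greatest common divisor of the forms $P_l\circ F$ thus has degree at most $\eta b$. By Lemma \ref{lem regular}, every linear form vanishing on $I^\mp$ becomes divisible by $z$ after substitution of $F$. So if a form $P$ vanishes to order $\mu$ along the linear space $I^\mp$, then $z^\mu$ divides $P\circ F$. Hence one of the forms $P_l$, say $P$, has order $\mu\leq\eta b$ along $I^\mp$.

\medskip
\textbf{Step 2}: We bound the multiplicities of $h_1F$.

Let $x\in H\setminus I^\pm$. Then $F$ is regular at $x$, and $F(x)\in I^\mp$. In a standard affine chart containing $F(x)$, some derivative $\partial^\nu P$ with $|\nu|=\mu$ does not vanish identically on $I^\mp$. Let $Q$ be its homogenization in degree $b$. By \eqref{eq sums}, the Jacobian determinant of $F$ has multiplicity at most $(n+1)(d-1)$ at $x$. So \eqref{eq toug1} and Proposition \ref{prop ram} give
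\begin{align*}
\mult_x(h_1F)\leq\mult_x(P\circ F)&\leq\mult_x(Q\circ F)+2(n+1)d\mu\\
&\leq(2n+3)\eta db=\tfrac12\varepsilon db\leq\varepsilon\deg(h_1F).
\end{align*}
We take $r=(i+1)t$, which is at most $i_0t$.
\end{proof}

\subsection{A lower bound for the degree of a product}

\begin{thrm}\label{thrm cancel}
For every $\delta\in(0,1)$ there is an integer $T(\delta)$ with the following property. If, for a given sign, $\beta^\pm(h)\geq\delta\deg h$ and $\alpha^\pm(g)\geq\delta\deg g$, then
\begin{equation*}
\deg(hf^{\pm t}g)\geq\tfrac34\deg(hf^{\pm t})\,\alpha^\pm(g)\qquad\text{for all }t\geq T(\delta).
\end{equation*}
\end{thrm}

\begin{proof}
We treat the upper sign. The other case is obtained by exchanging $(f,I^+,d_+)$ and $(f^{-1},I^-,d_-)$.

Let $\varepsilon=1/(24(n+1))$, and let $r\leq r_0$ be given by Proposition \ref{prop mult}. Choose $T(\delta)\geq r_0$ with $\varepsilon\delta d_+^{T(\delta)-r_0}\geq1$. For $t\geq T(\delta)$, set
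\begin{equation*}
s=t-r,\qquad h'=hf^r,\qquad g'=f^sg .
\end{equation*}
Since $\deg g'\geq d_+^s\alpha^+(g)\geq \delta d_+^s\deg g$, we have $\deg g\leq\varepsilon\deg g'$. We apply Corollary \ref{cor drop} to $h'g'$, and divide the prime divisors $E$ into two classes.

Suppose first that $c_E(g')\in H\setminus I^+$. Then $\mu_E\leq\varepsilon\deg h'$ by the choice of $r$. By \eqref{eq sums}, these divisors contribute at most
\begin{equation*}
3\varepsilon\deg(h')\sum_Ej_E(g')\deg E\leq3(n+1)\varepsilon\deg(h')\deg(g').
\end{equation*}

Suppose next that $c_E(g')\in\Af^n\cup I^+$. Then $c_E(g')\notin I^-$, so \eqref{eq poles} gives $e_E(g)=d_-^se_E(g')\geq e_E(g')$. As $f^*\omega=\omega$, we have $g'^*\omega=g^*\omega$, and \eqref{eq jE} shows that $j_E(g')\leq j_E(g)$. Since $\mu_E\leq\deg h'$, these divisors contribute at most
\begin{equation*}
3\deg(h')\sum_Ej_E(g)\deg E\leq3(n+1)\deg(h')\deg(g)\leq3(n+1)\varepsilon\deg(h')\deg(g').
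\end{equation*}

Adding the two contributions, we get $\deg(h'g')\geq\frac34\deg(h')\deg(g')$. Finally, $\deg h'\geq d_+^{-s}\deg(hf^t)$ and $\deg g'\geq d_+^s\alpha^+(g)$, which completes the proof.
\end{proof}

\begin{cor}\label{cor cancel}
Theorem \ref{thrmx cancel} holds with $c=\frac34\delta_0^2$ and $T=T(\delta_0)$.
\end{cor}

\begin{proof}
Combine Corollary \ref{cor reduced} and Theorem \ref{thrm cancel} with $\deg(hf^{\pm t})\geq d_\pm^t\beta^\pm(h)$.
\end{proof}

\section{The action on a hyperbolic space}\label{sec axis}

\subsection{The projection onto the axis}
For $x,y\in G$, set
\begin{equation*}
\rho(x,y)=\log\deg(x^{-1}y),\qquad\dist(x,y)=\rho(x,y)+\rho(y,x).
\end{equation*}
Both functions are non-negative, are invariant under left multiplication, and satisfy the triangle inequality. Thus $\dist$ is a pseudometric on $G$, and diameters will refer to it unless stated otherwise. On $\ax$ we have
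\begin{equation}\label{eq axis}
\dist(f^s,f^t)=|t-s|\log(d_+d_-),\qquad\rho(f^s,f^t)-\rho(f^t,f^s)=(t-s)\log\frac{d_+}{d_-}.
\end{equation}

For $x\in G$, the integer $\deg(f^{-t}x)$ tends to infinity with $|t|$. Let $p(x)$ be the least $t\in\ZZ$ minimizing it, and put $\pi(x)=f^{p(x)}$. The map $\pi$ is the identity on $\ax$.

\begin{thrm}\label{thrm contract}
There is $C_0>0$ such that, for all $x,y\in G$ with $\dist(\pi x,\pi y)\geq C_0$,
\begin{equation}\label{eq contract}
\dist(x,y)\geq\dist(x,\pi x)+\dist(\pi x,\pi y)+\dist(\pi y,y)-C_0 .
\end{equation}
\end{thrm}

\begin{proof}
Let $q(x)$ be an integer minimizing $t\mapsto\deg(x^{-1}f^t)$. In the factorization
\begin{equation*}
x^{-1}y=\big(x^{-1}f^{q(x)}\big)\,f^{p(y)-q(x)}\,\big(f^{-p(y)}y\big),
\end{equation*}
the first factor is right reduced and the last one is left reduced. If $|p(y)-q(x)|\geq T$, then Theorem \ref{thrmx cancel} gives
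\begin{equation}\label{eq rho}
\rho(x,y)\geq\rho(x,f^{q(x)})+\rho(f^{q(x)},f^{p(y)})+\rho(f^{p(y)},y)+\log c .
\end{equation}
Take $y=x$. Since $\rho(x,x)=0$, we see that $|p(x)-q(x)|$ is bounded independently of $x$. So we may replace $q(x)$ by $p(x)$ in \eqref{eq rho} and in its hypothesis, after changing the constants. It remains to add this inequality to the one obtained by exchanging $x$ and $y$.
\end{proof}

We record two consequences, valid for all $x,y\in G$ and $a\in\ax$:
\begin{align}
\dist(\pi x,\pi y)&\leq\dist(x,y)+C_0,\label{eq lip}\\
\dist(x,a)&\geq\dist(x,\pi x)+\dist(\pi x,a)-2C_0 .\label{eq nearest}
\end{align}
They follow from \eqref{eq contract} when the two projections are at distance at least $C_0$. Otherwise, \eqref{eq lip} is clear and \eqref{eq nearest} follows from the triangle inequality.

\subsection{Maps preserving the axis}
For $u\in G$ and $j\in\ZZ$, write $u_j=f^juf^{-j}$. For an integer $R\geq1$, set
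\begin{equation*}
\cE_R=\{u\in G\ |\ \deg u_j\leq R\text{ for all }j\in\ZZ\},\qquad\cE=\bigcup_R\cE_R .
\end{equation*}
By \eqref{eq submult}, $\cE$ is a group. It contains $f$, and each $\cE_R$ is invariant under conjugation by $f$. The next lemma uses the parameter spaces of \cite{BlF}.

\begin{lem}\label{lem noether}
For every $R$ there is $J$ such that, if $\deg u_j\leq R$ for all $|j|\leq J$, then $u\in\cE_R$.
\end{lem}

\begin{proof}
Let $V$ be the set of $(n+1)$-tuples of forms of degree $R$, possibly with a common factor, which define a birational map. It is a Noetherian space for the Zariski topology, and it parametrizes all maps $u$ of degree at most $R$.

For fixed $j$, substitution yields a non-zero tuple of a fixed degree $R'$ which represents $u_j$ and depends polynomially on the point of $V$. The condition $\deg u_j\leq R$ says that this tuple has a common factor of degree at least $R'-R$. This condition is closed, because multiplication of a tuple by a form is a morphism of projective varieties. So the subsets of $V$ defined by the conditions with $|j|\leq J$ form a decreasing sequence of closed sets, which is stationary.
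\end{proof}

\begin{prop}\label{prop finite}
For every $R$, the set $\cE_R$ is finite.
\end{prop}

\begin{proof}
\textbf{Step 1}: We prove that $\cE\subset\Aut(\Af^n)$.

Let $u\in\cE$, and let $E\neq H$ be a prime divisor. Let $E_j$ be the closure of $f^j(E\cap\Af^n)$. Since $f^ju=u_jf^j$ and $f^j$ is an automorphism of $\Af^n$,
\begin{equation*}
e_E(f^ju)=e_{E_j}(u_j)\leq\deg u_j .
\end{equation*}
This is bounded for $j\in\ZZ$, so \eqref{eq poles} forces $e_E(u)=0$. Thus the affine components of $u$ have no pole in $\Af^n$, and they are polynomials. The same holds for $u^{-1}$.

\medskip
\textbf{Step 2}: We reduce the problem to the group $K$ of affine elements of $\cE$.

Let $u\in\cE$ and $w\in G$. By \eqref{eq range}, there is one $\delta>0$ for which Theorem \ref{thrm cancel} applies to $h=u_j$ and $g=w$, for every $j$ and both signs. For large $t$, we get
\begin{equation*}
\deg(f^{\pm t}uw)=\deg(u_{\pm t}f^{\pm t}w)\geq\tfrac34\deg(u_{\pm t}f^{\pm t})\,\alpha^\pm(w)=\tfrac34\deg(f^{\pm t}u)\,\alpha^\pm(w).
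\end{equation*}
Therefore
\begin{equation}\label{eq super}
\alpha^\pm(uw)\geq\tfrac34\,\alpha^\pm(u)\,\alpha^\pm(w).
\end{equation}
Suppose that $u,u'\in\cE$ satisfy $\alpha^\pm(u')\leq\frac43\alpha^\pm(u)$ for both signs. Taking $w=u^{-1}u'$ gives $\alpha^\pm(w)\leq\frac{16}{9}<2$. By Step 1 and Theorem \ref{thrm valley}(1), $\deg w=1$, so $w\in K$. On $\cE_R$, the functions $\alpha^\pm$ take values in $[R^{1-n},R]$. Hence $\cE_R$ is covered by finitely many cosets of $K$.

If $u\in K$, then \eqref{eq scale} and \eqref{eq super} give
\begin{equation*}
\alpha^\pm(f^j)\,\alpha^\pm(u)=\alpha^\pm(f^ju)=\alpha^\pm(u_jf^j)\geq\tfrac34\,\alpha^\pm(u_j)\,\alpha^\pm(f^j).
\end{equation*}
So $\alpha^\pm(u_j)\leq\frac43$, and $u_j$ is affine. Thus $K$ is the set of affine maps $u$ such that every $u_j$ is affine. It is a closed subgroup of the affine group, and $u\mapsto u_j$ is an algebraic automorphism of $K$.

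\medskip
\textbf{Step 3}: We prove that the identity component $K^0$ is trivial.

For $u\in K$, compare the leading parts in
\begin{equation*}
u_{j+1}f=fu_j,\qquad u_jf^{-1}=f^{-1}u_{j+1}.
\end{equation*}
The leading parts of $f$ and $f^{-1}$ vanish exactly on $\{x'=0\}$ and $\{x_0=0\}$ respectively. So the linear part of each $u_j$ preserves these two subspaces. It has the form $(x_0,x')\mapsto(a_jx_0,M_jx')$, and
\begin{equation}\label{eq linear}
M_{j+1}\circ\Phi=\Phi\circ M_j,\qquad a_j=a_{j+1}^{d_-}.
\end{equation}

Let $Z\subset K$ be an irreducible curve. The scalars $a_j$ and the entries of $M_j$ are elements of $k(Z)$. Let $v$ be a place of $k(Z)$ over $k$ with values in $\ZZ$, and extend the absolute value $\exp(-v)$ to an algebraic closure. We use the maximum norm on vectors; the operator norm of a matrix is then the maximum of the absolute values of its entries. The map $\Phi$ has coefficients in $k$ and vanishes only at the origin. So it is surjective, and $\|\Phi(y)\|=\|y\|^{d_+}$ for all $y$. By \eqref{eq linear}, $\|M_{j+1}\|=\|M_j\|^{d_+}$. Hence for all $j\geq0$,
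\begin{equation*}
\log\|M_0\|=d_+^j\log\|M_{-j}\|,\qquad\log|a_0|=d_-^j\log|a_j| .
\end{equation*}
All these logarithms are integers, so $\|M_0\|=|a_0|=1$. As this holds at every place, $M_0$ and $a_0$ are constant on $Z$. It follows that $K^0$ consists of translations.

Let $u\in K^0$ be the translation by $b=(b_0,b')$. Then $u_{1}$ and $u_{-1}$ are translations as well, so $f(x+b)-f(x)$ and $f^{-1}(x+b)-f^{-1}(x)$ are constant. Their terms of degree $d_+-1$ and $d_--1$ give
\begin{equation*}
D\Phi(x')\,b'=0,\qquad d_-\,x_0^{d_--1}b_0=0,
\end{equation*}
where $D\Phi$ is the Jacobian matrix. Its determinant is not identically zero, and $d_-\neq0$ in $k$. Hence $b=0$. So $K$ is finite, and so is $\cE_R$.
\end{proof}

\begin{prop}\label{prop bounded}
There are constants $R_0$ and $C_1$ such that, if $g\in G$ and $\diam\pi(g\ax)>C_1$, then $g\in\ax\cE_{R_0}$. Moreover $\cE=\ax\cE_{R_0}$, so that $\ax$ has finite index in $\cE$.
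\end{prop}

\begin{proof}
Let $y,y'\in g\ax$ satisfy $\pi y=f^a$ and $\pi y'=f^b$, where $a<b$ and $\dist(f^a,f^b)\geq C_0$. For $a\leq t\leq b$, \eqref{eq contract} and \eqref{eq axis} give
\begin{equation*}
\dist(y,f^t)+\dist(f^t,y')\leq\dist(y,y')+C_0 .
\end{equation*}
Put $s(t)=p(g^{-1}f^t)$. By \eqref{eq nearest}, translated by $g$, the left hand side is at least
\begin{equation*}
2\dist(f^t,gf^{s(t)})+\dist(y,y')-4C_0 .
\end{equation*}
Hence $\dist(f^t,gf^{s(t)})\leq3C_0$ for all $t\in[a,b]$. The second formula in \eqref{eq axis} then gives, for $t,t'\in[a,b]$,
\begin{equation*}
\big|(s(t')-t')-(s(t)-t)\big|\,\log\frac{d_-}{d_+}\leq12C_0 .
\end{equation*}

Let $t$ be an integer nearest to the midpoint of $[a,b]$, and let $u=f^{-t}gf^{s(t)}$. The last two bounds show that
\begin{equation*}
u_{-j}=f^{-(t+j)}gf^{s(t)+j}
\end{equation*}
has degree at most $R_0$ whenever $t+j\in[a,b]$, where $R_0$ depends only on $f$. If $b-a$ exceeds a constant depending only on $f$, then $u\in\cE_{R_0}$ by Lemma \ref{lem noether}. In that case $g=f^{t-s(t)}u_{s(t)}\in\ax\cE_{R_0}$, which proves the first assertion.

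If $g\in\cE$, then $\dist(f^j,gf^j)$ is bounded, so $\pi(g\ax)$ is unbounded by \eqref{eq lip}. Thus $\cE=\ax\cE_{R_0}$, and we conclude by Proposition \ref{prop finite}.
\end{proof}

\subsection{Verification of the projection axioms}

\begin{thrm}\label{thrm wpd}
The group $G$ acts by isometries on a hyperbolic geodesic space, and $f$ is a loxodromic WPD element for this action.
\end{thrm}

\begin{proof}
Let $\mathbf{Y}$ be the set of left cosets of $\cE$ in $G$. For $Y\in\mathbf{Y}$ and $x\in G$, set
\begin{equation*}
\pi_Y(x)=\{g\,\pi(g^{-1}x)\ |\ g\in Y\}\subset Y .
\end{equation*}
This definition is equivariant under $G$. For a subset $X\subset G$, let $\pi_Y(X)$ be the union of the sets $\pi_Y(x)$ with $x\in X$. We write $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$, also when $X$ or $Z$ is a point. The function $d_Y$ satisfies the triangle inequality.

\medskip
\textbf{Claim}: There is $C>0$ such that, for all distinct $Y,Z\in\mathbf{Y}$ and all $x,y\in G$:
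\begin{enumerate}
\item[(a)] $\diam\pi_Y(Z)\leq C$;
\item[(b)] if $d_Y(x,y)\geq C$, then $\dist(x,y)\geq\dist(x,Y)+d_Y(x,y)+\dist(y,Y)-C$;
\item[(c)] if $d_Y(x,Z)\geq3C$, then $\dist(x,Z)\geq\dist(x,Y)+C$.
\end{enumerate}
\medskip

By Proposition \ref{prop bounded}, $Y$ lies within a uniformly bounded distance of $g\ax$ for every $g\in Y$. So \eqref{eq nearest} gives
\begin{equation*}
\dist(x,a')\geq\dist(x,a)+\dist(a,a')-O(1)\qquad\text{for }a\in\pi_Y(x),\ a'\in Y .
\end{equation*}
If $a'\in\pi_Y(x)$ too, we add the symmetric inequality and find that $\pi_Y(x)$ has uniformly bounded diameter. Now (b) follows from Theorem \ref{thrm contract}.

If $Y=g\cE$ and $Z=g'\cE$ are distinct, then $g^{-1}g'\notin\cE$, so $\pi(g^{-1}g'\ax)$ has diameter at most $C_1$. Together with \eqref{eq lip}, this gives (a).

Under the hypothesis of (c), every $y\in Z$ satisfies $d_Y(x,y)\geq2C$ by (a). So (c) follows from (b). This proves the claim.

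\medskip
We check the axioms of Theorem \ref{thrm BBF} with $\theta=8C$. Axiom (P0) is (a).

For (P1), let $X,Y,Z$ be distinct and pick $x\in X$. If $d_Y(X,Z)>\theta$ and $d_Z(X,Y)>\theta$, then $d_Y(x,Z)$ and $d_Z(x,Y)$ both exceed $3C$. By (c), each of the numbers $\dist(x,Y)$ and $\dist(x,Z)$ is larger than the other, which is absurd.

For (P2), pick $x\in X$ and $y\in Z$. Let $Y\neq X,Z$ satisfy $d_Y(X,Z)>\theta$. Then $d_Y(x,y)>6C$, and by (b) the point
\begin{equation*}
\iota(Y)=\big(\dist(x,Y),\dist(y,Y)\big)
\end{equation*}
lies in the square $[0,\dist(x,y)]^2$. If $Y'$ is another such coset, then $d_Y(x,Y')\geq3C$ or $d_Y(y,Y')\geq3C$. By (c), $\iota(Y)$ and $\iota(Y')$ differ by at least $C$ in one coordinate. So there are finitely many such cosets.

\medskip
We now fix a finite generating set of $\cE$, and give each coset the corresponding Cayley graph structure. These graphs are isometric to each other, and are quasi-isometric to $\ZZ$. By \eqref{eq axis} and Proposition \ref{prop bounded}, the graph metric on $\cE$ is quasi-isometric to $\dist$. So the three axioms hold for the graph metrics, with another constant $\theta$. Theorem \ref{thrm BBF} provides an isometric action of $G$ on a hyperbolic space $\mathcal{C}(\mathbf{Y})$.

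Let $Y_0\subset\mathcal{C}(\mathbf{Y})$ be the Cayley graph of $\cE$, and let $o$ be the vertex given by the identity. Since $Y_0$ is isometrically embedded, $f$ is loxodromic. Fix $r>0$, and suppose that $g\in G$ moves both $o$ and $f^to$ by at most $r$. The nearest point projection of $gY_0$ to $Y_0$ then contains points within $2r$ of $o$ and of $f^to$. If $t$ is large in terms of $r$, this forces $gY_0=Y_0$, that is, $g\in\cE$. Only finitely many elements of $\cE$ move $o$ by at most $r$. Hence $f$ is WPD.
\end{proof}

\subsection{Normal subgroups}\label{sec end}

\begin{proof}[Proof of Theorems \ref{thrmx simple} and \ref{thrmx wpd}]
Let $k$ be an arbitrary field, with algebraic closure $\bar k$. The map $f$ is defined over the prime field, so it belongs to $\STame_n(k)$. By Theorem \ref{thrm wpd}, it is a loxodromic WPD element for an action of $\Cr_n(\bar k)$. It keeps this property in every subgroup which contains it. This proves Theorem \ref{thrmx wpd}(1).

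Let $\STame_n(k)\subset\Gamma\subset\Cr_n(k)$. The automorphisms $(x_0+P(x_1),x_1,\dots,x_m)$ with $P\in k[x_1]$ form a subgroup of $\Gamma$ which is not finitely generated. So $\Gamma$ is not virtually cyclic, and Theorem \ref{thrmx wpd}(2) follows from Theorem \ref{thrm DGO}(2).

By Theorem \ref{thrm DGO}(1), the normal closure $\mathcal{N}$ of some $f^N$ in $\Cr_n(k)$ is free. Then $\mathcal{N}\cap\Gamma$ is a normal subgroup of $\Gamma$, which is non-trivial because it contains $f^N$. It is free, whereas $\Gamma$ contains the non-cyclic abelian group above. So it is a proper subgroup, and $\Gamma$ is not simple.
\end{proof}

\end{document}
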